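\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\integer{\mathbb{Z}}
\def\complex{\mathbb{C}}
\def\EEE{\mathbb{E}}
\def\GG{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\OO{\mathcal{O}}
\def\TT{\mathcal{T}}
\def\VV{\mathcal{V}}
\def\var{\operatorname{var}}
\def\sgn{\operatorname{sgn}}
\def\Int{\operatorname{int}}
\def\MSD{\mathrm{MSD}}

\begin{document}

\title[Globally coupled quadratic maps]
{Violation of the law of large numbers for globally coupled quadratic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kaneko's system of $N$ quadratic maps $1-ax^2$, coupled with strength $\epsilon$ through their mean field, and the self-consistent transfer operator which describes it as $N\to\infty$.

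{\it Instability:} For every $a$ and every $0<\epsilon\le 1/10$, each fixed density which is the SRB density of a mixing Collet--Eckmann map is Lyapunov unstable in $L^1$. Arbitrarily small perturbations move the mean field by an amount independent of $\epsilon$. The union of the basins of these fixed densities is meagre.

{\it Saturation:} Take almost any $a$ for which the uncoupled map has a mixing absolutely continuous invariant measure, and any $L^1$ ball of densities. For all small $\epsilon>0$, the forward orbit of the ball accumulates on completely synchronised states. For all small $\epsilon$ in an open set accumulating at $0$, the ball contains an open set of initial laws for which the variance in time of the mean field stays bounded away from zero as $N\to\infty$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $F(x)=1-ax^2$, acting on $[-1,1]$, preserve a mixing absolutely continuous probability measure. Draw $N$ points independently according to some density, and iterate them by $F$. The variance in time of their average is then a constant divided by $N$. In 1990, Kaneko \cite{Ka} let the points interact through this average:
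\begin{equation}\label{gcm}
x_i(n+1)=(1-\epsilon)F(x_i(n))+\epsilon h_n\,,\qquad h_n=\frac1N\sum_{j=1}^NF(x_j(n))\,.
\end{equation}
He found numerically that, even for weak coupling, the variance of the {\it mean field} $h_n$ stops decreasing when $N$ is large. He called this saturation a {\it violation of the law of large numbers.} Pikovsky and Kurths \cite{PK} explained that the limit $N\to\infty$ is governed by a nonlinear, or {\it self-consistent,} transfer operator, whose orbits need not approach a fixed point. Ershov and Potapov \cite{EP} gave heuristic arguments that fluctuations persist at arbitrarily weak coupling, and Shibata and Kaneko \cite{SK} related them numerically to the periodic windows of the quadratic family. We refer to \cite{Ta} for a survey.

The rigorous theory has so far dealt with other local maps, and at weak coupling its conclusions go the other way. J\"arvenp\"a\"a \cite{Ja} and Keller \cite{Ke} proved that there is no violation for smooth expanding circle maps, and Keller did so also for certain tent maps. There are stability results for Anosov diffeomorphisms \cite{BLS} and for intermittent maps \cite{BK}. Propagation of chaos holds uniformly in time for expanding maps \cite{ETT} and for maps with noise \cite{TT}. Bardet, Keller, and Zweim\"uller \cite{BKZ} analysed an expanding model whose fixed point attracts every $L^1$ density at weak coupling, and loses stability above a threshold. They remarked that Kaneko's quadratic system had not been seriously attacked. To our knowledge, it has remained open whether its chaotic equilibria are stable, and whether saturation occurs at arbitrarily weak coupling for a fixed mixing $F$.

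We address both questions. Our first main result, Theorem~\ref{t.unst}, says that an equilibrium given by a mixing Collet--Eckmann map is {\it never} stable in $L^1$, and that a generic density converges to no such equilibrium. Theorem~\ref{t.reach} shows that at weak coupling the instability is as large as possible: for almost every mixing $F$, a small change of the initial density can lead the population to any prescribed state. Theorem~\ref{t.msd} then gives saturation in Kaneko's own sense (first $n\to\infty$, then $N\to\infty$), for arbitrarily weak couplings, and for open sets of initial laws which become dense in $L^1$ as $\epsilon\to0$.

Several questions are left open. Theorem~\ref{t.msd} is proved for an open set of couplings accumulating at zero, not for all small couplings. Our perturbations are small in $L^1$ but not in a smooth norm, and we do not decide what happens for one specified initial law, such as Lebesgue measure. We do not treat the exceptional equilibria which are not Collet--Eckmann, nor the prediction of \cite{EP} that typical fluctuations are of order $\epsilon$.

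\smallskip
Let us describe the ideas. The starting point is the work of Baladi, Benedicks, and Schnellmann \cite{BBS}. The invariant density of a good unimodal map has square root singularities, or {\it spikes,} along the postcritical orbit. By truncating at a level adapted to the size $s$ of a parameter change, they showed that the response is essentially of order $|s|^{1/2}$, and that it is governed by the {\it displacement of the spikes,} which is macroscopic after about $|\log|s||$ iterates. We use this as a means of control. A change of the parameter during a single time step (a {\it kick}) hardly affects the density, and yet it sends a spike wherever we wish. Sending the same spike back to the critical point again and again, we turn a small but definite mass into an arbitrarily concentrated {\it cluster.} Repeating this operation, we convert the whole population into clusters whose orbits we prescribe. (Steering critical orbits in order to concentrate mass goes back, for single maps, to Hofbauer and Keller \cite{HK}; see also Thunberg \cite{Th}. Directing a chaotic orbit by small kicks is the targeting method of \cite{SOGY}.)

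Two difficulties arise. First, the kicks might also concentrate mass which we do not control. We prevent this by inserting {\it random pairs of kicks which fix the cluster and move all other points,} and by truncating the remaining density at a level adapted to the time before the next kick (Proposition~\ref{p.cluster}). Second, the parameter in \eqref{gcm} is not at our disposal: the population itself must produce the kicks, exactly. We show that {\it a small added mass can correct any sufficiently small error in the mean field, over a time interval of any length} (Proposition~\ref{p.means}). This rests on Wiener's Tauberian theorem.

The rest of this section contains the definitions and statements. Section~\ref{s.prel} collects facts about a single quadratic map. Theorems~\ref{t.unst} and~\ref{t.reach} are proved in Section~\ref{s.unst}, and Theorem~\ref{t.msd} in Section~\ref{s.msd}. The appendix contains the proof of Proposition~\ref{p.means}.

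\subsection{Setting}

Let $0<a\le2$ and $0\le\epsilon\le1/10$. For a probability measure $\nu$ on $[-1,1]$, let $\TT\nu$ be the image of $\nu$ under $(1-\epsilon)F+\epsilon\int F\,d\nu$. The mean field of $\nu$ is the sequence $h_n=\int F\,d\TT^n\nu$. The empirical measures of \eqref{gcm} evolve according to $\TT$. A {\it density} is always a probability density, $\|\cdot\|$ is the $L^1$ norm, and $B(\varphi,\eta)$ is the open ball in the space of densities. The map $(\epsilon,\nu)\mapsto\TT\nu$ is continuous for the weak topology, and for the $L^1$ topology on densities.

Put $b=(1-\epsilon)a$, $I=[-b,b]$, and $f_t(y)=t-y^2$. Then $f_t(I)\subset I$ if $b^2-b\le t\le b$. In the coordinate $y=bx$, which we use in all proofs, the measures $\nu_n=\TT^n\nu$ satisfy
\begin{equation}\label{sc1}
\nu_{n+1}=(f_{t_n})_*\nu_n\,,\qquad t_n=b-\frac{\epsilon}{1-\epsilon}\int y^2\,d\nu_n\,.
\end{equation}
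Write $m(\nu)=\int y\,d\nu$. If $\epsilon>0$ and the first equation in \eqref{sc1} holds, then the second is equivalent to
\begin{equation}\label{sc2}
m(\nu_{n+1})=\mu(t_n)\,,\qquad\text{where}\quad\mu(t):=\frac{t-(1-\epsilon)b}{\epsilon}\,,
\end{equation}
and in this case $h_n=\mu(t_n)/b$.

\begin{definition}[Good parameters, turbulent equilibria]
A parameter $t<2$ is {\it good} if $f_t$ is topologically mixing on $J_t=[t-t^2,t]$ and satisfies the Collet--Eckmann condition, i.e., $|(f_t^n)'(t)|$ grows exponentially. Then $t>3/2$, and $f_t$ has a unique invariant density $\rho_t$, whose support is $J_t$. We write $\GG$ for the set of good parameters. A {\it turbulent equilibrium} is a fixed point of $\TT$ of the form $\rho_t$ with $t\in\GG$.
\end{definition}

The set $\GG$ has positive Lebesgue measure \cite{BC,Yo}, and it contains almost every $t$ for which $f_t$ has a mixing absolutely continuous invariant probability measure \cite{AM1}. By \eqref{sc2}, given $t\in\GG$ and a small $\epsilon$, the density $\rho_t$ is an equilibrium for $a=(t-\epsilon m(\rho_t))/(1-\epsilon)^2$.

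\subsection{Instability of turbulent equilibria}

\begin{theorem}[Instability]\label{t.unst}
Let $0<a\le2$ and $0<\epsilon\le1/10$.

{\rm(i)} Let $\rho_t$ be a turbulent equilibrium, with mean field $h_*$. Every $L^1$ neighbourhood of $\rho_t$ contains a density whose mean field satisfies $|h_n-h_*|\ge c(t)$ for some $n$. Here $c(t)>0$ depends only on $t$.

{\rm(ii)} The densities $\varphi$ such that $\TT^n\varphi$ converges in $L^1$ to some turbulent equilibrium form a meagre subset of the space of densities.
\end{theorem}

By contrast, if $\epsilon=0$ and $a\in\GG$, then $\rho_a$ is stable and attracts every density.

\subsection{A stronger result for weak coupling}

The next statement does not assume that an equilibrium exists.

\begin{theorem}[All states are reached]\label{t.reach}
For almost every $a\in\GG$, every density $\varphi$, every $\eta>0$, and every compact interval $Q\subset(1-a,1)$, there is $\epsilon_0>0$ such that, for all $0<\epsilon<\epsilon_0$, the weak closure of $\bigcup_n\TT^nB(\varphi,\eta)$ contains every probability measure on $Q$.
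\end{theorem}

In particular Dirac masses are reached. Since $\TT\delta_x=\delta_{F(x)}$, the population can synchronise, and its mean field can follow an orbit of $F$, as closely and for as long as we like.

\subsection{Saturation of the mean square deviation}

Let $x_1(0),x_2(0),\dots$ be independent, with density $\psi$. Run \eqref{gcm} with the first $N$ of them, and put
$$
\MSD_N=\liminf_{T\to\infty}\Big[\frac1T\sum_{n<T}h_n^2-\Big(\frac1T\sum_{n<T}h_n\Big)^2\Big]\,.
$$

\begin{theorem}[Violation of the law of large numbers]\label{t.msd}
For almost every $a\in\GG$ there is an open set $E_a\subset(0,1/10)$, accumulating at $0$, with the following property. For every density $\varphi$, every $\eta>0$, and every sufficiently small $\epsilon\in E_a$, the ball $B(\varphi,\eta)$ contains a nonempty open set of densities $\psi$ for which
$$
\liminf_{N\to\infty}\MSD_N>0\qquad\text{almost surely.}
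$$
\end{theorem}

\section{Preliminaries -- Truncation -- Tracks}\label{s.prel}

In this section, $t\in\GG$, $f=f_t$, $J=J_t$, $\rho=\rho_t$, and $I=[-b,b]$ is any interval with $b^2-b<t<b$. Thus $J\subset\Int I$ and $|f'|\le4$ on $I$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Mixing and expansion}

Let $\LL$ be the transfer operator of $f$, and let $\var$ denote variation over $\real$. We use two known estimates. By the spectral gap of Keller and Nowicki \cite{KN}, there is $\xi<1$ such that
\begin{equation}\label{mix}
\Big\|\LL^n\varphi-\rho\int\varphi\Big\|\le C\xi^n\var\varphi
\end{equation}
for all $\varphi$ supported in $I$. In particular, $\LL^n\varphi\to\rho$ for every density $\varphi$ on $I$. By Nowicki and van Strien \cite{NvS}, for all Borel sets $E$ and all $n$,
\begin{equation}\label{nvs}
|I\cap f^{-n}E|\le C|E|^{1/2}\,,\qquad\text{and hence}\quad\int_E\rho\le C|E|^{1/2}\,.
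\end{equation}
Recall also that every subinterval of $J$ is mapped onto $J$ by an iterate of $f$.

\begin{lemma}[Expansion]\label{l.exp}
There are $r_0,\alpha>0$ such that, for intervals $V\subset I$, points $y\in I$, and $0<\delta\le1$,
\begin{align}
|V|&\le C\xi^n|f^nV|^\alpha&&\text{if }|f^nV|\le r_0\,,\label{shrink}\\
|(f^n)'(y)|&\ge c\,\delta^{1/\alpha}\xi^{-n}&&\text{if }|f^k(y)|\ge\delta\text{ for }0\le k<n\,.\label{expand}
\end{align}
\end{lemma}

\begin{proof}
Choose $r_0<|J|$ so that intervals of length $r_0$ have $\rho$-measure at most $1/2$. If $|f^nV|\le r_0$, then \eqref{mix} for $\varphi=1_V$ gives $|V|\le C\xi^n$. Applying this at time $n+\lfloor\log_4(r_0/|f^nV|)\rfloor$ gives \eqref{shrink}. For \eqref{expand}, take $V\ni y$ with $|f^nV|=c\delta^{1/\alpha}$ and $c$ small. Then $|f^kV|\le\xi^{n-k}\delta/2$ for $k<n$ by \eqref{shrink}, so that $f^n$ has bounded distortion on $V$, and \eqref{expand} follows.
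\end{proof}

Let $p$ be the positive fixed point of $f$, and put $\bar y=m(\rho)$.

\begin{lemma}[Periodic orbits on both sides of the mean]\label{l.per}
The points of $\Int J$ which reach $p$ without meeting $0$ are dense in $J$, and their orbits lie in $\Int J$. We have $\bar y<p$. There is a periodic orbit $O\subset\Int J$ whose average is smaller than $\bar y$, and a backward orbit of $p$ in $\Int J$ which converges to $O$.
\end{lemma}

\begin{proof}
If $f^nV=J$, then $f^n-p$ changes sign at a point of $\Int V$. This point is not a local extremum of $f^n$, so that its orbit avoids $0$. Since $0$ is the only point of $\Int J$ mapped to $\partial J$, the first claim follows. From $\bar y=t-\int y^2\rho<t-\bar y^2$ we get $\bar y<p$.

Let $S_n=\sum_{k<n}(f^k-\bar y)$. Suppose that $u=\inf_{n\ge0}S_n$ is bounded on $J$. We have $u\le S_1+u\circ f$, and integrating against $\rho$ shows that equality holds $\rho$-almost everywhere. The $S_n$ are then uniformly bounded $\rho$-almost everywhere, and so on $J$ by continuity. This is false at $p$. Hence there are $y\in J$ and $n$ with $S_n(y)$ as negative as we like.

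Take $V$ with $y\in V\subset J$ and $|f^nV|=r_0$. Then $f^{n+k}V=J$ for some $k$ depending only on $r_0$, so that $V$ contains a fixed point $y'$ of $f^{n+k}$. By \eqref{shrink}, $S_{n+k}(y')\le S_n(y)+C<0$. The orbit $O$ of $y'$ avoids $0$ and $\partial J$ because $0$ is not periodic, and it is repelling by \eqref{expand}. Finally, take a point near $O$ as in the first claim, and pull it back along $O$.
\end{proof}

\subsection{Truncated densities}

Let $G=f_{t_{n-1}}\circ\dots\circ f_{t_0}$, with $n\ge1$, be a composition of maps preserving $I$. For an orbit $y=y_0,y_1,\dots,y_n=G(y)$, put
$$
X_G(y)=\sum_{k<n}\frac1{|y_k|}\prod_{l=k}^{n-1}\frac1{|2y_l|}\,.
$$
This is large when $G(y)$ lies high on a spike, and it replaces the tower level of \cite{BBS}. Note that
\begin{equation}\label{cocycle}
X_{H\circ G}=\frac{X_G}{|H'|\circ G}+X_H\circ G\,,
\end{equation}
and that $X_{f^n}(y)\le C\delta^{-1-1/\alpha}$ under the hypothesis of \eqref{expand}.

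\begin{lemma}[Truncation at level $M$]\label{l.trunc}
Let $\varphi\ge0$ be supported in $I$, and let $M\ge1$. Then $G_*\varphi$ is the sum of a nonnegative function of variation at most $CM\var\varphi$ and a function of norm at most $\int_{\{X_G>M\}}\varphi$. Consequently, for all $k$,
\begin{equation}\label{trunc}
\Big\|\LL^kG_*\varphi-\rho\int\varphi\Big\|\le CM\xi^k\var\varphi+2\int_{\{X_G>M\}}\varphi\,.
\end{equation}
The constant $C$ does not depend on $G$.
\end{lemma}

\begin{proof}
Put $d_k=\prod_{l<k}|2y_l|$ and $S=\sum_{k<n}d_k/|y_k|=|G'(y)|X_G(y)$. Let $|y'-y|\le1/(4S)$. From
$$
|y'_{k+1}-y_{k+1}|=|2y_k|\,|y'_k-y_k|\,\Big|1+\frac{y'_k-y_k}{2y_k}\Big|
$$
and $e^{1/4}<2$, we get inductively $|y_k'-y_k|\le2d_k|y'-y|\le|y_k|/2$ for $k<n$. So the maximal monotonicity interval $Z\subset I$ of $G$ containing $y$ has length at least $1/(4S)$. If $X_G(y)\le M$, it follows that $y$ belongs to
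$$
Z'=\{z\in Z\mid 1/|G'(z)|\le4M|Z|\}\,.
$$
Since $G$ has negative Schwarzian derivative, $1/|G'|$ is convex on $Z$. Therefore $Z'$ is an interval and $\var G_*(\varphi1_{Z'})\le CM|Z|\var\varphi$. Summing over $Z$ gives the decomposition, and \eqref{mix} gives \eqref{trunc}.
\end{proof}

\begin{corollary}\label{c.trunc}
Fix $n$. Uniformly for $G$ as above, for $\varphi\ge0$ supported in $I$, and for $s$ with $J+s\subset I$, we have
$$
\Big\|\LL^kG_*\varphi-\rho\int\varphi\Big\|\le Ce^{-ck}\var\varphi\,,\qquad
\|\LL^kG_*\rho(\cdot-s)-\rho\|\le Ce^{-ck}\,.
$$
\end{corollary}

\begin{proof}
Each $\pm y_l$ is a monic polynomial in $y$ of degree at most $2^n$. Hence $|\{X_G>M\}|\le CM^{-c}$, and the first bound is \eqref{trunc} with $M=\xi^{-k/2}$. By \eqref{nvs} and \eqref{expand} with $\delta=e^{-j}$, we have $X_{f^j}\le Ce^{Cj}$ outside a set of measure $Cje^{-j/2}$. Apply Lemma~\ref{l.trunc} to $f^j$ and the uniform density on $J$. With \eqref{mix}, this gives functions $\rho^{(j)}\ge0$ on $J$ such that $\|\rho-\rho^{(j)}\|\le Ce^{-cj}$ and $\var\rho^{(j)}\le Ce^{Cj}$. Now use the first bound for $\rho^{(j)}(\cdot-s)$, with $j$ a small multiple of $k$.
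\end{proof}

\subsection{Tracks -- Orbits with prescribed means}\label{ss.tracks}

We now write $t_*$ for the parameter of $f$. Let $g(y)=\sqrt{t_*-y}$. For small $\delta>0$, the interval $K=[f(t_*-\delta),t_*-\delta]$ satisfies $g(K)\subset K$, and these intervals exhaust $\Int J$. Since $g$ is decreasing and has no orbit of period two, $g^k\to p$ uniformly on $K$. Let $K^+$ be the interval corresponding to $\delta/2$. We take $K$ so large that $\Int K$ contains $O$ and the backward orbit of $p$ from Lemma~\ref{l.per}.

Given an endpoint $z$, signs $(\sigma_k)_{k\ge1}$, and parameters $(t_{-k})_{k\ge1}$, put
$$
y_0=z\,,\qquad y_{-k}=\sigma_k\sqrt{t_{-k}-y_{-k+1}}\,.
$$
We call $(z,\sigma)$ a {\it track} if, for $t_{-k}\equiv t_*$, all the $y_{-k}$ are defined and lie in $K$. They are then bounded away from $0$ for $k\ge1$. By \eqref{expand}, the composition of a fixed large number of consecutive inverse branches along a track is a contraction on a neighbourhood of definite size. So there are $r>0$ and $\xi_1<1$ with the following property. For endpoints within $r$ of $z$ and parameters within $r$ of $t_*$, the orbit with signs $\sigma$ is defined, and any two such orbits satisfy
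\begin{equation}\label{shadow}
|y_{-k}-y'_{-k}|\le C\xi_1^k|y_0-y_0'|+C\sum_{j=1}^k\xi_1^{k-j}|t_{-j}-t'_{-j}|\,.
\end{equation}

For $w\in[0,1]$ we define a random sign sequence $\Sigma_w$. With probability $w$, all signs are $+$. Otherwise we take $q_0+j$ signs $+$, with $j$ uniformly distributed between $1$ and the period of $O$, followed by the signs of the backward orbit from $p$ to $O$. If $q_0$ is large, this gives tracks for all $z\in K$. For a constant parameter $t$ near $t_*$, \eqref{shadow} gives
\begin{equation}\label{mw}
|\EEE\,y_{-k}-m_w(t)|\le C\xi_1^k\,,\qquad m_w(t)=w\,m_1(t)+(1-w)\,m_0(t)\,,
\end{equation}
where $m_1(t)$ is the positive fixed point of $f_t$, and $m_0(t)$ is the average of the continuation of $O$. We have $m_0(t_*)<\bar y<m_1(t_*)$.

The following proposition is proved in Appendix~\ref{app}. It is essential that $\kappa$ does not depend on $n$.

\begin{proposition}[Prescribed means]\label{p.means}
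If $K$ is large enough, there are $\kappa>0$ and $q\ge1$ with the following property. Let $z\in K^+$ and $n\ge q$. Let $|t_{-k}-t_*|\le\kappa$ for $1\le k\le n$, and $|\beta_k-\bar y|\le\kappa$ for $q\le k\le n$. Then there are random signs $\sigma_1,\dots,\sigma_n$ such that the orbit with endpoint $z$ satisfies
$$
y_{-k}\in K\quad\text{and}\quad\EEE\,y_{-k}=\beta_k\,,\qquad q\le k\le n\,.
$$
\end{proposition}

We decrease $\kappa$ so that, for parameters within $\kappa$ of $t_*$, all tracks remain in $K^+$, and $K^+\subset J_t$.

\begin{corollary}\label{c.means}
Let $|t_k-t_*|\le\kappa$ for $0\le k<n$, and $|\beta_k-\bar y|<\kappa$ for $0\le k\le n$. There is a density $\psi$ on $K^+$ whose image under $f_{t_{k-1}}\circ\dots\circ f_{t_0}$ has mean $\beta_k$, for each $0\le k\le n$.
\end{corollary}

\begin{proof}
The vectors of means of densities on $K^+$ form a convex subset of $\real^{n+1}$. Append $q$ parameters $t_*$, apply Proposition~\ref{p.means}, and smooth the resulting atomic measure. This shows that the closure of the convex set contains the closed cube. So the set itself contains the open cube.
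\end{proof}

\section{Instability --- Proof of Theorems~\ref{t.unst} and~\ref{t.reach}}\label{s.unst}

\subsection{The main construction}

A {\it string} is a finite sequence of parameters $t_0,\dots,t_{n-1}$. The {\it images} of a measure along the string are its images under the maps $f_{t_{k-1}}\circ\dots\circ f_{t_0}$. We state three results, deduce both theorems from them, and then prove them.

\begin{proposition}[Creating a cluster]\label{p.cluster}
Let $t\in\GG$ and $b^2-b<t<b$. For every small $\zeta>0$ there is $\theta\in(0,\zeta]$ with the following property. For all $z\in J_t$ and $\gamma>0$, there is a string in $[t-\zeta,t+\zeta]$ along which all images of $\rho_t$ are within $\zeta$ of $\rho_t$ in $L^1$, and the last image is within $\gamma$ of $(1-\theta)\rho_t+\theta\chi$, for some density $\chi$ on $I\cap[z-\gamma,z+\gamma]$.
\end{proposition}

The point is that $\theta$ does not depend on $\gamma$.

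Fix $t_*\in\GG$, and let $\bar y=m(\rho_{t_*})$, $K$, $K^+$, $\kappa$, and $q$ be as in Section~\ref{ss.tracks}. They do not depend on $\epsilon$.

\begin{definition}[Tame parameters, accessible measures]
A parameter $t$ is {\it tame} if $|t-t_*|<\kappa$, $b^2-b<t<b$, and $|\mu(t)-\bar y|<\kappa/2$. A probability measure $\nu$ is {\it accessible from $t$} if, for every $\zeta>0$, there are a random track taking finitely many values, and tame parameters $(t_{-k})_{k\ge1}$ equal to $t$ for large $k$, such that the law of $y_0$ is within Wasserstein distance $\zeta$ of $\nu$, and
$$
|\EEE\,y_{-k}-\mu(t_{-k-1})|\le\zeta\,,\qquad\forall k\ge0\,.
$$
\end{definition}

\begin{proposition}[Reaching accessible measures]\label{p.reach}
Let $\varphi_k=\TT^k\varphi_0$ be an orbit of densities with parameters $t_k$, and let $0<\eta<1/2$. Assume that $|m(\varphi_0)-\bar y|<\kappa/2$, that $t_0,\dots,t_{n_1-1}$ are tame, and that some tame $t\in\GG$ satisfies
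\begin{equation}\label{hyp}
|m(\rho_t)-\mu(t)|+2\|\varphi_{n_1}-\rho_t\|\le\eta\kappa/4\,.
\end{equation}
Let $\VV$ be a weak neighbourhood of a measure accessible from $t$. Then there are $\eta'\le2\eta$, $n\ge n_1$, and a density $\psi$ on $K^+$ with $m(\psi)=m(\varphi_0)$, such that
$$
\TT^n\big((1-\eta')\varphi_0+\eta'\psi\big)\in\VV\,.
$$
\end{proposition}

\begin{lemma}[Pulling back a perturbation]\label{l.lift}
Let $b\ge3/2$, let $\varphi$ be a density which is positive almost everywhere on $I$, and put $\varphi_k=\TT^k\varphi$. The numbers
$$
e_k=\int|y|\min(\varphi_k(y),\varphi_k(-y))\,dy
$$
are positive. For $n_0\ge2$ there is $C_0$, depending only on $n_0$ and on a lower bound for $e_0,\dots,e_{n_0-1}$, with the following property. If $\eta\le1/C_0$, and $\psi$ is a density on $[t_{n_0-1}-t_{n_0-2}^2,t_{n_0-1}]$ with $m(\psi)=m(\varphi_{n_0})$, then
$$
(1-\eta)\varphi_{n_0}+\eta\psi\in\TT^{n_0}B(\varphi,C_0\eta)\,.
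$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.unst}]
Let $\rho_t$ be a turbulent equilibrium, and take $t_*=t$. Then $\mu(t)=\bar y$, and \eqref{sc1} gives $b>t>b(1-\epsilon a)\ge b^2-b$. So $t$ is tame.

For each $L$, Proposition~\ref{p.means} gives, after shifting time, a random $f_t$-orbit $y_{-L},\dots,y_0,y_1$ in $K$ with $\EEE\,y_1=\bar y+\kappa$, and $\EEE\,y_{-k}=\bar y$ for $0\le k\le L$. Choose $j$ uniformly in $\{1,\dots,L\}$. Follow this orbit from time $0$ back to time $-j$, and continue with the signs $\Sigma_w$, where $m_w(t)=\bar y$. By \eqref{mw}, the resulting random track satisfies $|\EEE\,y_{-k}-\bar y|\le C/L$ for all $k\ge0$. So any limit point $\nu$ of the laws of $y_0$, as $L\to\infty$, is accessible from $t$. It satisfies $\int y^2d\nu=\int y^2\rho_t-\kappa$, so that its mean field at time $0$ is
$$
h_*+a\kappa/b^2\ge h_*+\kappa/2\,.
$$
Proposition~\ref{p.reach}, with $\varphi_0=\rho_t$ and $\eta$ arbitrarily small, gives (i) with $c(t)=\kappa/4$.

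For (ii), consider the closed sets of densities
$$
A_{j,n}=\{\varphi\mid|h_k-h_l|\le1/j\ \text{ for all }k,l\ge n\}\,.
$$
The almost everywhere positive densities form a dense $G_\delta$. So it suffices to show that such a density $\varphi$, with $\varphi_k\to\rho_t$, lies on the boundary of some $A_{j,n}$. Take $j>8/\kappa$, and $n$ with $\varphi\in A_{j,n}$. Take $n_0>n+1$ so large that $t_k$ is tame for $k\ge n_0-1$, and that the interval in Lemma~\ref{l.lift} contains $K^+$. For every $\eta>0$, Proposition~\ref{p.reach} applies to the orbit of $\varphi_{n_0}$, with $n_1$ large. By Lemma~\ref{l.lift}, we get densities arbitrarily close to $\varphi$ with $|h_k-h_*|\ge\kappa/4$ for some $k\ge n$. Since $|h_n-h_*|\le1/j$ for $\varphi$, those which are close enough to $\varphi$ do not belong to $A_{j,n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.reach}]
The map $t\mapsto\rho_t\in L^1$ is measurable on $\GG$, being a pointwise limit of continuous maps. By the theorems of Lusin and Lebesgue, almost every $a\in\GG$ is a density point of $\{t\in\GG\mid\|\rho_t-\rho_a\|<\zeta\}$ for every $\zeta>0$. Fix such an $a$. Take $t_*=a$, and $K$ with $aQ\subset\Int K$. The solution of $\mu(t)=\bar y$ is $a+O(\epsilon)$, and $\mu'=1/\epsilon$. Hence we may choose $t=t(\epsilon)\in\GG$ with
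\begin{equation}\label{choice}
\mu(t)\to\bar y\quad\text{and}\quad\|\rho_t-\rho_a\|\to0\qquad\text{as }\epsilon\to0\,.
\end{equation}

We may assume that $\varphi$ is positive. For $\epsilon=0$ we have $\varphi_k\to\rho_a$, and we fix $n_0\ge2$ such that $|m(\varphi_k)-\bar y|<\kappa/4$ for $k\ge n_0$. Each $\varphi_k$ depends continuously on $\epsilon$. So, for small $\epsilon$, Lemma~\ref{l.lift} holds with a uniform $C_0\ge 2$, and its interval contains $K^+$. Put $\eta_1=\min(\eta,1)/(2C_0)$, and fix $n_1$ such that $\|\varphi_{n_0+n_1}-\rho_a\|<\eta_1\kappa/16$ for $\epsilon=0$. By \eqref{sc2} and \eqref{choice}, for small $\epsilon>0$ Proposition~\ref{p.reach} applies to the orbit of $\varphi_{n_0}$, with $\eta_1$ in place of $\eta$. With Lemma~\ref{l.lift}, this shows that the weak closure $\mathcal R$ of $\bigcup_n\TT^nB(\varphi,\eta)$ contains all measures accessible from $t$.

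The set $\mathcal R$ is closed and forward invariant. It is thus enough to show that each finitely supported $\nu$ on $K$ is an iterate of an accessible measure. Choose $w$ with $m_w(t)=\mu(t)$. Let $y_0$ have law $\nu$, take independent signs $\Sigma_w$, and define the parameters recursively by
$$
\mu(t_{-k-1})=\EEE\,y_{-k}\,,\qquad k\ge0\,.
$$
They are all $a+O(\epsilon)$, so that the orbits are defined. By \eqref{sc2}, the laws $\nu_{-k}$ of $y_{-k}$ satisfy $\TT^k\nu_{-k}=\nu$. By \eqref{shadow} and \eqref{mw},
$$
|t_{-k-1}-t|\le C\epsilon\Big(\xi_1^k+\sum_{j=1}^k\xi_1^{k-j}|t_{-j}-t|\Big)\,,
$$
so that $t_{-k}\to t$ if $\epsilon$ is small, independently of $\nu$. Take $k_0$ large. Then $t_{-k}$ is tame for $k>k_0$, and $y_{-k_0}$ is so close to $\{p\}\cup O$ that it forms a track with the remaining signs. Replacing $t_{-k}$ by $t$ for all very large $k$ creates arbitrarily small errors, again by \eqref{shadow} and \eqref{mw}. Thus $\nu_{-k_0}$ is accessible from $t$.
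\end{proof}

\subsection{The effect of repeated spike displacement: Proof of Proposition~\ref{p.cluster}}

We use the notation of Section~\ref{s.prel}. Fix $0<s_0\le\zeta$ such that $\|\rho(\cdot-s)-\rho\|\le\zeta/10$ for $|s|\le s_0$. Push-forwards do not increase $L^1$ distances. So a step $f_{t+s}$ with $|s|\le s_0$ increases the distance to $\rho$ by at most $\zeta/10$, and a step $f$ does not increase it.

{\it Step 1: The string.} By Lemma~\ref{l.per} and density of the preimages of $0$, we can choose $|s_1|,|s_2|\le s_0$ so that $p+s_1$ first meets $0$ after $q_1$ iterates, and $t+s_2$ reaches $p$ after $q_2$ iterates without meeting $0$. For $|\omega|\le s_0/4$, put
\begin{align*}
\Psi(y)&=f^{q_2}\big(f^{q_1+1}(f(y)+s_1)+s_2\big)\,,\\
\Delta_\omega(y)&=f(y+\omega)+2p\omega+\omega^2=f(y)-2\omega(y-p)\,.
\end{align*}
Both maps fix $p$, and $\Psi'(p)=0$. Let $\omega_0,\omega_1,\dots$ be independent and uniform in $[-s_0/4,s_0/4]$. Let $\tau_j=\lceil(3/2)^j\tau\rceil$, with $\tau$ large. For $Y_0\in J$, {\it stage $j$} is the passage from $Y_j$ to
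$$
Y_{j+1}=f^{\tau_j}\circ\Psi\circ\Delta_{\omega_j}(Y_j)\,.
$$
The translation by $\omega_j$ is realised by a kick in the preceding step (for $j=0$, by a preliminary step $f_{t+\omega_0}$). So the stages form an infinite string in $[t-s_0,t+s_0]$, with four kicks per stage.

By Corollary~\ref{c.trunc}, if $Y_0$ has density $\rho$, then the density of each $Y_j$ is within $\sum_iCe^{-c\tau_i}\le\zeta/2$ of $\rho$. Hence all images of $\rho$ along the string are within $\zeta$ of $\rho$.

Put $u_j=|Y_j-p|$ and $A=\{Y_0\in J\mid u_j\to0\}$. We have $u_{j+1}\le C4^{\tau_j}u_j^2$. So, for large $\tau$, the inequality $u_j\le4^{-3\tau_j}$ passes from $j$ to $j+1$, and $A$ contains a neighbourhood of $p$. Thus $\theta:=\int_A\rho>0$. Since this mass converges to a point, we also have $\theta\le\zeta$.

{\it Step 2: The other points avoid the critical point.} Say that stage $j$ {\it succeeds} if $u_{j+1}\ge e^{-j-1}$, and if all points to which $f$ is applied during the stage are at distance at least $\delta_j=e^{-j^2}$ from $0$.

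Condition on $\omega_0,\dots,\omega_{j-1}$ and $Y_0$, and suppose that $u_j\ge e^{-j}$. Then $Y_j+\omega_j$ and $\Delta_{\omega_j}(Y_j)$ are uniformly distributed on intervals of length at least $ce^{-j}$. By Corollary~\ref{c.trunc} and \eqref{nvs}, the first requirement fails with probability at most $Ce^{-j/2}+Ce^{j-c\tau_j}$. Next, $\Psi$ and its partial compositions are fixed nonconstant polynomials, and the preimage of a set $E\subset I$ under each of them has measure at most $C|E|^c$. So, by \eqref{nvs}, the second requirement fails with probability at most $C\tau_je^j\delta_j^{\,c}$.

Both bounds are summable. By the Borel--Cantelli lemma and Fubini's theorem, we can fix $(\omega_j)$, and hence $A$ and $\theta$, so that for almost every $Y_0$ only finitely many stages with $u_j\ge e^{-j}$ fail. If $Y_0\notin A$, then $u_j\ge e^{-j}$ infinitely often. By induction, {\it for almost every $Y_0\notin A$, all sufficiently late stages succeed.}

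{\it Step 3: The other points return to equilibrium.} Let $G_j$ be the composition which sends $Y_0+\omega_0$ to $\Psi\circ\Delta_{\omega_j}(Y_j)$. By \eqref{expand}, each initial part $H$ of a successful stage $i$ satisfies $1/|H'|+X_H\le Ce^{Ci^2}$. So \eqref{cocycle} gives
$$
\log X_{G_j}(Y_0+\omega_0)\le Cj^3
$$
for almost every $Y_0\notin A$ and all large $j$. Approximate $\rho1_{J\setminus A}$ in $L^1$ by functions of bounded variation, and apply \eqref{trunc} with $k=\tau_j$, at the level $M=\xi^{-\tau_j/2}$. Since $\tau_j$ grows exponentially, both terms on the right hand side become negligible. So the image of $\rho1_{J\setminus A}$ under $Y_0\mapsto Y_j$ converges to $(1-\theta)\rho$ in $L^1$. The image of $\rho1_A$ converges weakly to $\theta\delta_p$.

Finally, given $z$ and $\gamma$, choose $|s|\le s_0$ and $k$ with $\|\rho(\cdot-s)-\rho\|\le\gamma/2$ and $f^k(p+s)=z$. Stop the infinite string at $Y_j$, with $j$ large, add the kick $s$ to its last step, and append $k$ steps $f$. \qed

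\subsection{Restoring self-consistency: Proof of Proposition~\ref{p.reach}}

Given a string, put $\mu_0=m(\varphi_0)$ and $\mu_k=\mu(t_{k-1})$. The {\it defect} of a measure at time $k$ is the mean of its $k$th image minus $\mu_k$. By \eqref{sc2}, if all defects vanish, then the images form an orbit of $\TT$.

Let $\zeta>0$ be small. Take a random track and parameters $(t_{-k})$ as in the definition of accessibility, for the measure $\nu$ of which $\VV$ is a neighbourhood. Say that there are $d$ tracks, with probabilities $\pi_1,\dots,\pi_d$. Take $L\ge q/\zeta$ such that $t_{-k}=t$ for $k\ge L$. Apply Proposition~\ref{p.cluster} with a tolerance $\zeta'\le\epsilon\zeta/d$ so small that all parameters in $[t-\zeta',t+\zeta']$ are tame. This gives $\theta$, and we choose $R$ with $(1-\theta)^R\le\zeta$. Below, the constants in $O(\zeta)$ depend only on $t_*$ and $K$.

{\it Step 1: Turning the population into clusters.} We assign the masses $w_j=\theta(1-\theta)^{j-1}$, $1\le j\le R$, to tracks $i(j)$, each time choosing a track which has so far received no more than its share. No track then ever exceeds its share by more than $\theta$, so that
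\begin{equation}\label{share}
\sum_{i=1}^d\Big|\sum_{l\le j,\,i(l)=i}w_l-\pi_i\sum_{l\le j}w_l\Big|\le2d\theta\le2\zeta\,,\qquad\forall j\le R\,.
\end{equation}
Our string consists of four parts:
\begin{itemize}
\item the parameters $t_0,\dots,t_{n_1-1}$;
\item the parameter $t$, repeated at least $q$ times, and until the image of $\varphi_0$ is within $\zeta$ of $\rho_t$;
\item strings $S_1,\dots,S_R$ given by Proposition~\ref{p.cluster};
\item the parameters $t_{-L},\dots,t_{-1}$.
\end{itemize}
We choose the $S_j$ in the order $j=R,\dots,1$. Suppose that the part of the string after $S_j$ is known, and has length $H$. Pull back track $i(j)$ along this part, and let $z_j\in K^+\subset J_t$ be the point obtained. Then $S_j$ is the string for $z=z_j$ and $\gamma=4^{-H}\zeta/R$.

By linearity, after $S_j$ the image of $\varphi_0$ is within $2\zeta$ in $L^1$ of the sum of $(1-\theta)^j\rho_t$ and clusters of masses $w_1,\dots,w_j$. By the choice of $\gamma$, each cluster stays within $\zeta$ of its track until the end of the string. By \eqref{shadow}, the kicks move the tracks by $O(\zeta)$. They also change $\mu_k$ by at most $\zeta'/\epsilon\le\zeta$. So, by \eqref{share}, the defect of $\varphi_0$ during $S_j$ is
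$$
(1-\theta)^{j-1}\big(m(\rho_t)-\mu(t)\big)+O(\zeta)\,.
$$
Using \eqref{hyp}, we conclude that the defects $\delta_k$ of $\varphi_0$ satisfy $|\delta_k|\le\eta\kappa/4+O(\zeta)\le\eta\kappa/2$ at all times. In the fourth part they are $O(\zeta)$, and the last image of $\varphi_0$ is within Wasserstein distance $O(\zeta)$ of $\nu$.

{\it Step 2: Reducing the defect.} Choose a track with probabilities $\pi_i$ and, independently, a time $l$ uniformly among the last $L$ times. Pull the track back from the end of the string to time $l$. From there, pull back to time $0$ by Proposition~\ref{p.means}, so that the conditional mean at each time $k\le l-q$ equals
$$
\mu_k-\frac{1-\eta}{\eta}\,\delta_k\in[\bar y-\kappa,\bar y+\kappa]\,.
$$
Let $\psi_1$ be the law of the initial point, and consider $(1-\eta)\varphi_0+\eta\psi_1$. Conditionally on $l$, its defect vanishes for $k\le l-q$, and is $O(\zeta)$ for $k\ge l$. For each $k$, the remaining case has probability at most $q/L\le\zeta$. So its defects are $O(\zeta)$ at all times, and its last image is within $O(\zeta)$ of $\nu$. This remains true if we smooth $\psi_1$ slightly, to a density on $K^+$.

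{\it Step 3: Removing the defect.} By Corollary~\ref{c.means}, a convex combination with a further density on $K^+$, of weight $O(\zeta)$, has zero defect at all times. Its images form an orbit of $\TT$, which ends in $\VV$ if $\zeta$ is small. The vanishing of the defect at time $0$ gives $m(\psi)=m(\varphi_0)$. \qed

\subsection{The initial time steps: Proof of Lemma~\ref{l.lift}}

By \eqref{sc1}, we have $b(1-b/9)\le t_k\le b$. Since $b(1-b/9)^2>1$ for $3/2\le b\le2$, it follows that $0<t_k<t_{k-1}^2$. By induction, $\varphi_k$ is positive almost everywhere on an interval with $0$ in its interior, and this interval contains $[t_{k-1}-t_{k-2}^2,t_{k-1}]$ if $k\ge2$. In particular $e_k>0$.

The odd function $o_k(y)=\sgn(y)\min(\varphi_k(y),\varphi_k(-y))$ satisfies $|o_k|\le\varphi_k$, $(f_{t_k})_*o_k=0$, and $\int y\,o_k=e_k$. Put $\chi_{n_0}=\eta(\psi-\varphi_{n_0})$ and, for $k<n_0$,
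$$
\chi_k=\varphi_k\cdot\frac{\chi_{k+1}}{\varphi_{k+1}}\circ f_{t_k}+\lambda_ko_k\,,
$$
with $\lambda_k$ chosen so that $\int y\chi_k=0$. Inductively, $\int\chi_k=0$ and $\chi_k\ge-C\eta\varphi_k$, so that $\|\chi_k\|\le2C\eta$. For small $\eta$, the $\varphi_k+\chi_k$ are thus densities. They have the same means as the $\varphi_k$, and each is mapped to the next by $f_{t_k}$. By \eqref{sc2} they form an orbit of $\TT$. \qed

\section{Saturation --- Proof of Theorem~\ref{t.msd}}\label{s.msd}

We combine Theorem~\ref{t.reach} with the existence of stable oscillating states. Such states, attached to periodic windows, were observed numerically in \cite{SK}.

\begin{proposition}[Trapping regions]\label{p.trap}
For almost every $a\in\GG$ there is an open set $E_a\subset(0,1/10)$, accumulating at $0$, with the following property. For each $\epsilon\in E_a$ there are $L\ge1$ and a weakly open set $\OO$ of probability measures such that:

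{\rm(a)} $\TT\OO\subset\OO$;

{\rm(b)} for each $\nu\in\OO$, two of the parameters $t_0,\dots,t_L$ differ by at least $1/L$;

{\rm(c)} $\TT^2\nu\in\OO$ for some $\nu$ supported in $\{0\le y\le\sqrt2\}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.msd}]
Apply Theorem~\ref{t.reach} with $Q=[0,0.95]$, which contains $[0,\sqrt2/b]$ when $b\ge3/2$. By (c), for small $\epsilon\in E_a$ there is $n$ such that the open set $\{\psi\in B(\varphi,\eta)\mid\TT^n\psi\in\OO\}$ is nonempty. For $\psi$ in this set, the empirical measures of the initial points converge weakly to $\psi$, almost surely. So for all large $N$ they enter $\OO$ at time $n$, and they stay there by (a). By (b) and \eqref{sc2}, the mean field then varies by at least $1/(b\epsilon L)$ in every later block of $L+1$ steps. This bounds $\MSD_N$ from below, independently of $N$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.trap}}

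{\it Step 1: A periodic window at the right distance.} Write $c_j(t)=f_t^j(0)$ and $D_j=\prod_{l=1}^j(-2c_l(a))$, with $D_0=1$. By Levin \cite{Le}, the sum $\mathcal J=\sum_{j\ge0}1/D_j$ is nonzero for $a\in\GG$. By Avila and Moreira \cite{AM2}, for almost every $a\in\GG$ the critical orbit is equidistributed for $\rho_a$, and $n^{-1}\log|D_n|\to\int\log|2y|\,\rho_a>0$.

So, for small $\delta$, the averages of $\log|2y|-\log^+(\delta/|y|)$ along the critical orbit converge to some $2\lambda>0$. Consider the infinitely many times $n$ at which the Birkhoff sums of this function minus $\lambda$ reach a new maximum. They satisfy $|D_n/D_{j-1}|\ge e^{\lambda(n-j+1)}\delta/|c_j(a)|$ for $1\le j\le n$, whence
\begin{equation}\label{hyptime}
\sum_{j=1}^n\frac{|D_{j-1}|}{|c_j(a)|}\le C|D_n|\,.
\end{equation}
Let $\upsilon>0$ be small and $|s||D_n|\le\upsilon$. (This is the admissible pair condition of \cite{BBS}, without its polynomial factor.) The differences $\Delta_j=c_j(a+s)-c_j(a)$ satisfy $\Delta_1=s$ and $\Delta_{j+1}=s-(2c_j(a)+\Delta_j)\Delta_j$. Using \eqref{hyptime}, we get by induction on $j\le n$ that
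\begin{equation}\label{param}
\sum_{l=1}^j\frac{|\Delta_l|}{|c_l(a)|}\le C\upsilon\,,\qquad\Delta_{j+1}=sD_j\Big(\sum_{i=0}^j\frac1{D_i}+O(\upsilon)\Big)\,.
\end{equation}
Since $\mathcal J\ne0$, the function $c_{n+1}$ maps $[a-\upsilon/|D_n|,a]$ onto a subinterval of $J_a$ whose length is bounded below. A fixed iterate $f_a^k$ maps every such subinterval onto $J_a$. So, for large $n$, the function $c_{n+1+k}$ vanishes at some $t^*\in[a-\upsilon/|D_n|,a)$.

From now on $c_j=c_j(t^*)$, and $P$ is the period of $0$ under $f_{t^*}$. By \eqref{hyptime} and \eqref{param}, we have $n<P\le n+1+k$ and
$$
\Gamma:=\sum_{1\le i\le j<P}\ \prod_{l=i}^j|2c_l|\le C|D_n|\,.
$$
Let $\bar c\le1$ be the average of the cycle. The equation $\mu(t^*)=\bar c$ reads $a-t^*=\epsilon(2a-\epsilon a-\bar c)$, and it has a solution $0<\epsilon\le a-t^*$. For this coupling, the uniform measure on the cycle is fixed by $\TT$, and $\epsilon\Gamma\le C$. We take $n$ so large that
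\begin{equation}\label{gain}
\epsilon\,(1+\Gamma/P)\le1/64\,.
\end{equation}
We shall prove (a), (b), and (c) for all couplings near this $\epsilon$. The set $E_a$ is the union of these neighbourhoods over $n$.

{\it Step 2: Invariance.} Put $R_1=2\sigma$ and $R_{j+1}=|2c_j|R_j+2\sigma$, so that $\sum_{j=1}^PR_j=2\sigma(P+\Gamma)$. Let $U_j=(c_j-R_j,c_j+R_j)$ for $1\le j\le P$, with indices taken modulo $P$. Choose $\sigma>0$ so small that the $\overline U_j$ are disjoint, $R_j^2\le\sigma$, and $4^PR_P<1$. If $|t-t^*|<\sigma$, then $f_t(\overline U_j)\subset U_{j+1}$ for all $j$, and $f_t^P$ contracts $\overline U_P$.

Suppose that $\nu(U_j)>1/P-\tau$ for all $j$. By \eqref{sc1} and \eqref{gain}, the parameter $t_0$ of $\nu$ satisfies
$$
|t_0-t^*|\le2\epsilon\Big(\frac4P\sum_jR_j+4P\tau\Big)\le\frac\sigma2\,,
$$
provided $\tau>0$ is small. For nearby couplings we still have $|t_0-t^*|<\sigma$. Put $w_j=(1-\tau)/P$ for $j<P$, and $w_P=(1-\tau)/P+\tau$. For $L>2/\tau$, the weakly open set
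$$
\OO_L=\{\nu\mid\text{for some }i,\ \nu(U_{j+i})>w_j-1/L\text{ for all }j\}
$$
is therefore forward invariant, which is (a).

{\it Step 3: Oscillation.} We claim that, for some $L$, property (b) holds on $\OO_L$ for all couplings within $1/L$ of $\epsilon$. Otherwise, a weak limit as $L\to\infty$ gives a measure $\nu$ with $\nu(\overline U_{j+i})=w_j$ for all $j$, whose parameters for the coupling $\epsilon$ are all equal to some $t$ with $|t-t^*|<\sigma$. Its images approach the attracting cycle $z_j\in U_j$ of $f_t$. Hence
$$
\mu(t)=m(\TT^l\nu)=\frac{1-\tau}P\sum_jz_j+\tau z_{l+i}+o(1)\qquad\text{as }l\to\infty\,.
$$
This is absurd, because the $z_j$ are distinct.

{\it Step 4: A preimage.} Define $t'$ by $\mu(t')=P^{-1}\sum_j|c_j|$. Then $|c_j|\le t^*\le t'\le b$, so that the points $v_j=\sqrt{t'-|c_j|}$ lie in $[0,\sqrt2]$. By \eqref{sc2}, the first two parameters of $P^{-1}\sum_j\delta_{v_j}$ are $t'$ and $t^*$, and they send $v_j$ to $c_{j+1}$. If $\tau$ was chosen small enough, then by continuity the first two parameters of $\nu=\sum_jw_j\delta_{v_j}$ send each $v_j$ into $U_{j+1}$, for all couplings near $\epsilon$. Thus $\TT^2\nu\in\OO_L$, which is (c). \qed

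\appendix
\section{Proof of Proposition~\ref{p.means}}\label{app}

We use the notation of Section~\ref{ss.tracks}. By a {\it homoclinic orbit} we mean an $f$-orbit $(y_l)_{l\in\integer}$ in $\Int J$ with $y_l=p$ and $y_{-l}>0$ for all large $l$. Then $y_{-l}\to p$ exponentially fast.

\begin{lemma}[Homoclinic orbits span $\ell^1$]\label{l.wiener}
The sequences $(y_l-p)_{l\in\integer}$, where $(y_l)$ is a homoclinic orbit, span a dense subspace of $\ell^1(\integer)$.
\end{lemma}

\begin{proof}
The span is shift invariant. If it is not dense, then by Wiener's Tauberian theorem there is $z\in\complex$, with $|z|=1$, such that $\sum_lz^{-l}(y_l-p)=0$ for all homoclinic orbits.

The principal branch of $g$ maps the hyperbolic domain $\Omega=(\complex\setminus\real)\cup\Int J$ to itself, and $|g'(p)|<1$. So $U=\sum_{k\ge0}z^k(g^k-p)$ is holomorphic on $\Omega$, and
\begin{equation}\label{funct}
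U(y)=y-p+z\,U\big(\sqrt{t_*-y}\,\big)\,.
\end{equation}
Suppose that $\pm y\in\Int J$, and that $y$ reaches $p$ without meeting $0$. Pulling back $y$ and $-y$ by $g$ gives two homoclinic orbits with the same future, so that $U(y)=U(-y)$. By Lemma~\ref{l.per} and the identity theorem, $U$ extends to an even holomorphic function on $\Omega\cup(-\Omega)$.

The right hand side of \eqref{funct} now extends $U$ to $\complex\setminus(-\infty,t_*-t_*^2]$. Being even, $U$ is entire. By \eqref{funct}, its maximum modulus satisfies $M(R)\le R+p+M(\sqrt{R+2})$, so that $M(R)=O(R)$. Thus $U$ is affine and even, hence constant. This contradicts \eqref{funct}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.means}]
By Lemma~\ref{l.wiener}, there are homoclinic orbits $y^1,\dots,y^d$ and real numbers $a_1,\dots,a_d$ such that $v_l=\sum_ia_i(y_l^i-p)$ satisfies
$$
|v_0-1|+\sum_{l\ne0}|v_l|\le1/4\,.
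$$
Adding the constant orbit $p$ to the list, we may assume that $\sum_ia_i=0$. Fix $\lambda_0>0$ with $\lambda_0|a_i|\le1/d$ for all $i$. We require $\Int K$ to contain these orbits.

Let $\ell$ be large, put $L=2\ell+1$, and let $W_i$ be the word formed by the signs of $y^i_\ell,y^i_{\ell-1},\dots,y^i_{-\ell}$. Consider a sign sequence made of at least $\ell$ signs $+$, followed by any concatenation of these words. Let $\gamma>0$ be small. Choose $\ell$ large and then $\kappa$ small, depending on $\gamma$. By \eqref{shadow} and induction over the words, the orbit of any $z\in K^+$ is within $\gamma$ of $p$ just before each word. During a word $W_i$ centred at time $-k$, it lies in $K$ and satisfies
\begin{equation}\label{word}
|y_{-k+l}-y_l^i|\le C\gamma\,(\xi_1^{\ell-l}+1/L)\,,\qquad|l|\le\ell\,,
\end{equation}
with $C$ independent of $\ell$ and $\gamma$. (We put $t_{-k}=t_*$ for $k>n$.)

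Let $q>3\ell$. Take $\lambda_k\in[-\lambda_0,\lambda_0]$ for $q\le k\le n$, and $\lambda_k=0$ for all other $k\ge1$. Choose a residue class modulo $L$ uniformly. Independently for each $k>2\ell$ in this class, centre at time $-k$ the word $W_i$, with probability $1/d+\lambda_ka_i$. Use the sign $+$ before the first word. By \eqref{word}, for $q\le k\le n$,
$$
L\,(\EEE\,y_{-k}-m_+)=\sum_{|l|\le\ell}\lambda_{k+l}v_l+O(\gamma)\,,\qquad
m_+:=p+\frac1{Ld}\sum_i\sum_{|l|\le\ell}(y_l^i-p)\,.
$$
If $\gamma$ is small, the right hand side is within $\lambda_0/2$ of $\lambda_k$. It depends continuously on $(\lambda_k)$. By Brouwer's theorem, we can therefore realise every sequence of means within $\lambda_0/(2L)$ of $m_+$. For large $\ell$ we have $m_+>\bar y$.

It remains to move the centre of this cube to $\bar y$. Put $m_-=m_0(t_*)<\bar y$, and choose $w\in(0,1)$ with $wm_++(1-w)m_-=\bar y$. Put $\kappa_1=w\lambda_0/(4L)$. Take the signs $\Sigma_0$, preceded by $\ell$ signs $+$. By \eqref{shadow} and \eqref{mw}, if $q$ is large and $\kappa\le\kappa_1$ is small, then for $k\ge q$ they give points in $K$ with means within $\kappa_1$ of $m_-$. Use these signs with probability $1-w$, and the previous construction with probability $w$. This realises every sequence of means within $\kappa$ of $\bar y$.
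\end{proof}

\end{document}
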